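\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}[Prop]{Lemma}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}

\begin{document}

\title[Small balls of SRB measures]{Small balls of SRB measures: a sharp Kaplan--Yorke formula and Makarov's law for hyperbolic attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2010]{37C45, 37D20, 37C40, 60F15}
\keywords{SRB measures, Hausdorff measures, Lyapunov dimension, law of the iterated logarithm}

\begin{abstract}
Consider a mixing hyperbolic attractor of a $C^2$ diffeomorphism in any dimension, with no assumption of conformality, domination or bunching. For almost every smooth perturbation, we express the logarithm of the SRB measure of a typical ball of radius $r$ through singular values of the derivative, with an error polynomial in $\log\log(1/r)$. We deduce Makarov's law of the iterated logarithm, with a strictly positive constant. In particular the SRB measure is singular to the Hausdorff measure of its own dimension. When that dimension is not an integer, the fluctuations are Gaussian.

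The proofs perturb the map at a point which the relevant orbit segments visit only once. This controls both the cancellations in the derivative cocycle and the overlaps between different pieces of the attractor.
\end{abstract}

\maketitle

\section{Introduction}

Our starting point is the work of Wang, Qu and Cao \cite{WQC}, who approximate the dimension of a hyperbolic SRB measure by the dimensions of horseshoes when the stable direction is one dimensional. With several stable directions, the obstacle is that one does not know how the measure is distributed across them. For typical hyperbolic attractors we determine the measure of small balls, to a precision much finer than the dimension.

Let $f$ be a $C^2$ diffeomorphism of a closed $d$-dimensional Riemannian manifold $M$. Let $\Lambda=\bigcap_{n\ge0}f^n(U)$ be a \emph{hyperbolic attractor}: $U$ is open, $f(\overline U)\subset U$, and $T_\Lambda M=E^u\oplus E^s$ is a hyperbolic splitting. We assume that $u=\dim E^u\geq1$ and that $f|_\Lambda$ is topologically mixing. The Anosov case $\Lambda=M$ is allowed. Let $\mu$ be the SRB measure, and let
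\[
\lambda_1\ge\dots\ge\lambda_d,\qquad S_l=\lambda_1+\dots+\lambda_l
\]
be its Lyapunov exponents, with multiplicity, and their partial sums. Let $k$ be the largest index with $S_k\ge0$. The \emph{Lyapunov dimension} is
\[
D=k+\frac{S_k}{|\lambda_{k+1}|}\quad\text{if }k<d,\qquad D=d\quad\text{if }k=d.
\]

Kaplan and Yorke \cite{KY,FKYY} conjectured that typically $\dim_H\mu=D$. Ledrappier \cite{Le} proved the upper bound, and Young \cite{Yo} proved equality on surfaces. In any dimension $\mu$ is exact dimensional, by Ledrappier and Young \cite{LY} and Barreira, Pesin and Schmeling \cite{BPS}, but equality can fail, for instance for product systems. It was proved for random diffeomorphisms by Ledrappier and Young \cite{LY2}, and for certain coupled baker's maps by Gr\"oger and Hunt \cite{GH}. Related formulas for iterated function systems and repellers are due to Falconer \cite{Fa}, Feng and Simon \cite{FS}, Li, Pan, Tong and Xu \cite{LPTX}, and Li, Pan and Zhang \cite{LPZ}. These results identify a dimension, that is, the leading term of $\log\mu(B(x,r))$.

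We measure typicality with a Hilbert cube of perturbations, in the spirit of Kaloshin and Hunt \cite{KH}. Embed $M$ isometrically in $\R^p$, and let $\Pi$ be the nearest point projection onto $M$. Fix a smooth $\zeta:\R^p\to[0,1]$ which equals $1$ on the unit ball and is supported in the ball of radius $2$. Let $Z_q$ be a maximal $2^{-q-1}$-separated subset of $M$. Put
\begin{equation}\label{family}
f_t(y)=\Pi\Big(f(y)+\varepsilon\sum_{q\ge1}e^{-q^2}\sum_{z\in Z_q}\zeta\big(2^q(y-z)\big)\big(b_{q,z}+B_{q,z}(y-z)\big)\Big).
\end{equation}
The parameter $t$ consists of all entries of the vectors $b_{q,z}\in\R^p$ and the matrices $B_{q,z}\in\R^{p\times p}$. Under the probability $\PP$ these entries are independent and uniform in $[-1,1]$. The series converges in $C^\infty$. We fix any $\varepsilon>0$ so small that all $f_t$ lie in a small $C^2$ neighborhood of $f$. Then each $f_t$ has a mixing hyperbolic attractor in $U$. From now on $\Lambda$, $\mu$, $\lambda_i$ and $D$ refer to $f_t$.

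For $x\in\Lambda$ and $j\ge0$, let $\alpha_1(x,j)\ge\dots\ge\alpha_d(x,j)$ be the singular values of $Df_t^j$ at the point $f_t^{-j}x$. Define
\[
V_j(x,r)=\prod_{i=1}^d\min\Big\{1,\frac r{\alpha_i(x,j)}\Big\},\qquad V(x,r)=\max_{j\ge0}V_j(x,r).
\]
Up to a constant, $V_j$ is the volume of the set of vectors of length at most $1$ whose images under $Df_t^j$ have length at most $r$. Our first result says that the SRB measure of a ball is the largest volume attained by its linearized local preimages.

\begin{Main}\label{A}
For $\PP$-almost every $t$, for $\mu$-almost every $x$ and all sufficiently small $r$,
\[
\big|\log\mu(B(x,r))-\log V(x,r)\big|\le\Big(\log\log\frac1r\Big)^{13}.
\]
\end{Main}

By the Oseledets theorem, the leading term of this formula is $D\log r$, so $\dim_H\mu=D$. The purpose of the small error term is to reach the next order.

In conformal settings the next order is well understood. Makarov \cite{Ma} found the law of the iterated logarithm for harmonic measure, and Przytycki, Urba\'nski and Zdunik \cite{PUZ} established it for Gibbs measures on conformal repellers. Leplaideur and Saussol \cite{LS} proved a central limit theorem for the measure of balls for conformal repellers, Axiom A surface diffeomorphisms and a class of expanding skew products. There the geometry of the system lets one compare balls with cylinders. A general attractor offers no such comparison. Cylinders are long, thin and curved, many of them meet the same ball, and the Oseledets subspaces are only measurable.

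To state our second result, suppose $S_d<0$ and put $\chi=-\lambda_{k+1}>0$. Let $k_-$ be the number of exponents greater than $-\chi$, and $k_+$ the number greater than or equal to $-\chi$. Write
\[
D=(1-s)k_-+sk_+,\qquad 0\le s<1.
\]
For $l=k_\pm$, let $E^l(x)$ be the sum of the Oseledets subspaces of the $l$ largest exponents, and set
\[
\psi_l=\log\big|\det Df_t|_{E^l}\big|,\qquad \psi=(1-s)\psi_{k_-}+s\psi_{k_+}.
\]
The function $\psi$ is bounded and has mean zero. Finally put
\[
R(x,r)=\log\frac{\mu(B(x,r))}{r^D},\qquad L(r)=\sqrt{2\log\tfrac1r\,\log\log\log\tfrac1r}.
\]

\begin{Main}\label{B}
For $\PP$-almost every $t$ we have $S_d<0$, and the limit
\[
\varsigma^2=\frac1\chi\lim_{n\to\infty}\frac1n\int\Big(\sum_{i=0}^{n-1}\psi\circ f_t^i\Big)^2d\mu
\]
exists and lies in $(0,\infty)$. Moreover, the following hold.
\begin{enumerate}
\item $\limsup_{r\to0}R(x,r)/L(r)=\varsigma$ for $\mu$-almost every $x$.
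\item Let $\mathcal H_c$ be the Hausdorff measure with gauge $r^De^{cL(r)}$. Then $\mu\ll\mathcal H_c$ for $c>\varsigma$, and $\mu\perp\mathcal H_c$ for $c<\varsigma$. In particular, $\mu$ is carried by a set of zero $D$-dimensional Hausdorff measure.
\item If $D$ is not an integer, then $\liminf_{r\to0}R(x,r)/L(r)=-\varsigma$ almost everywhere, and the law of $R(\cdot,r)/\sqrt{\log(1/r)}$ under $\mu$ converges to the normal law $\mathcal N(0,\varsigma^2)$.
\end{enumerate}
\end{Main}

Thus the ratio $\log\mu(B(x,r))/\log r$ fluctuates around a non-integer $D$ on the scale $(\log\frac1r)^{-1/2}$. Both theorems use uniform hyperbolicity, and we make no claim about non-uniformly hyperbolic attractors.

The proofs go as follows. At scale $r=e^{-n}$ we replace $\mu$ by the image of a smooth measure under $n^2$ iterates. Most orbit segments of this length do not come back very close to themselves. A single term of \eqref{family} therefore changes the map at one point of the segment and at no other. The idea of perturbing at such a point appears in \cite{KH}. We use it twice.

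First, perturbing the derivative shows that norms of products along typical orbits are almost multiplicative. As in the avalanche principle of Goldstein and Schlag \cite{GS}, this makes the products stable. Here it replaces the bounded distortion property. Second, we sort pairs of nearby points by the last time their orbits were apart, as Falconer \cite{Fa} did for self-affine sets, and perturb the position at that time. These two steps give Theorem \ref{A}. For Theorem \ref{B} we compare $\log V$ with a Birkhoff sum of $\psi$ and approximate this sum by a martingale. Positivity of the variance comes from a Liv\v sic argument, using invariant cones as in Kalinin \cite{Ka}.

Section 2 collects the standard facts that we need and the properties of the family \eqref{family}. Section 3 contains the proofs.

\section{Preliminaries}

Balls are closed, and $d(\cdot,\cdot)$ is the Riemannian distance. Positive constants $C,c$ may change from line to line. In estimates integrated over $t$ they do not depend on $t$. When $t$ is fixed we write $f$ for $f_t$, and constants may depend on $t$.

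\subsection{Hausdorff measures}
We use the following density theorem; see \cite{PUZ} for its use in this context.

\begin{Prop}\label{density}
Let $h$ be an increasing gauge with $h(2r)\le Ch(r)$, and let $\nu$ be a finite Borel measure on $M$. If $\limsup_{r\to0}\nu(B(x,r))/h(r)$ is finite $\nu$-almost everywhere, then $\nu$ is absolutely continuous with respect to the Hausdorff measure of gauge $h$. If it is infinite $\nu$-almost everywhere, the two measures are mutually singular.
\end{Prop}

\subsection{Hyperbolic attractors, Markov partitions and Gibbs measures}
Replacing $U$ by a smaller trapping neighborhood, we may assume that the invariant cone fields extend to $\overline U$. Fix a probability $m$, independent of $t$, with smooth density and compact support in $U$. Define
\begin{align*}
T_j(z;\rho,r)=\{y:\ &d(f^iy,f^iz)\le\rho\text{ for }0\le i\le j,\\
&d(f^jy,f^jz)\le r\}.
\end{align*}
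The following facts are classical \cite{Bo,Vi}.

\begin{itemize}
\item[(H1)] Forward images of a smooth $u$-dimensional disc tangent to the unstable cones have bounded geometry and bounded volume distortion on small balls. Backward iteration contracts these images exponentially.

\item[(H2)] There is $\rho_0>0$ such that, for $z\in\Lambda\cup\bigcup_{i\ge0}f^i(\operatorname{supp}m)$,
\[
\vol T_j(z;\rho_0,\rho_0)\le Ce^{-cj}.
\]
Every $y$ in this set satisfies $d(f^iy,f^iz)\le C\big(d(y,z)+d(f^jy,f^jz)\big)$ for $0\le i\le j$.

\item[(H3)] There is $\theta<1$ such that, for Lipschitz $\varphi$,
\[
\Big|\int\varphi\circ f^N\,dm-\int\varphi\,d\mu\Big|\le C\theta^{2N}\|\varphi\|_{\rm Lip}.
\]
By Kantorovich duality and Markov's inequality, one can couple $x\sim\mu$ and $x'\sim m$ so that $d(x,f^Nx')\le\theta^N$ outside an event of probability $C\theta^N$.

\item[(H4)] A Markov partition gives a H\"older coding of $\Lambda$ by a mixing subshift of finite type. It identifies $\mu$ with a Gibbs measure. For admissible concatenations, $\mu[ww']$ is comparable to $\mu[w]\mu[w']$. If the events $A$ and $A'$ depend on the coordinates $\le0$ and $\ge n$ respectively, with $n\geq1$, then
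\[
|\mu(A\cap A')-\mu(A)\mu(A')|\le Ce^{-cn}\mu(A)\mu(A').
\]
\end{itemize}
We write $(\omega_i)_{i\in\mathbb Z}$ for the coding of a point.

\subsection{Martingale approximation}
Call a bounded function $\varphi$ \emph{well approximable} if, for every $P<\infty$,
\[
\big\|\varphi-\EE(\varphi\mid\omega_{-n},\dots,\omega_n)\big\|_{L^P(\mu)}
\]
decays faster than every power of $n$. The next statement is Gordin's method \cite{Go}.

\begin{Prop}\label{gordin}
Let $\varphi$ be well approximable with mean zero, and put $\varphi_j=\sum_{i=1}^j\varphi\circ f^{-i}$. Then $\sigma^2=\lim_j j^{-1}\int\varphi_j^2\,d\mu$ exists, and the following hold.
\begin{enumerate}
\item The law of $\varphi_j/\sqrt j$ converges to $\mathcal N(0,\sigma^2)$. Almost everywhere,
\[
\limsup_{j\to\infty}\frac{\pm\varphi_j}{\sqrt{2j\log\log j}}=\sigma.
\]
\item For each $K$, almost everywhere, for all large $n$ and all $j,j'\le Kn$,
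\[
|\varphi_j-\varphi_{j'}|\le|j-j'|^{1/2}n^{1/100}.
\]
\item If $\sigma=0$, then $\varphi=\Phi-\Phi\circ f^{-1}$ with $\Phi\in L^1(\mu)$.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $\cF_i$ be generated by the $\omega_a$ with $a\ge-i$. By (H4) and approximability, the series
\[
\Phi=\sum_{i\ge0}\EE(\varphi\circ f^{-i}\mid\cF_0)-\sum_{i\ge1}\big(\varphi\circ f^i-\EE(\varphi\circ f^i\mid\cF_0)\big)
\]
converges in every $L^P$. The function $\xi=\varphi+\Phi\circ f^{-1}-\Phi$ is $\cF_1$-measurable and satisfies $\EE(\xi\mid\cF_0)=0$. So $(\xi\circ f^{-i})$ is a stationary ergodic martingale difference sequence, and $\sigma=\|\xi\|_2$. This gives (3). Item (1) follows from the central limit theorem and the law of the iterated logarithm for such sequences \cite{HH,St}. Burkholder's inequality gives $\|\varphi_j-\varphi_{j'}\|_P\le C_P|j-j'|^{1/2}$. Taking $P$ large, the Borel--Cantelli lemma gives (2).
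\end{proof}

\subsection{Local perturbations}
A \emph{cell} of level $q$ is a pair $\mathfrak c=(q,z)$ with $z\in Z_q$. Its \emph{core} and its \emph{support} are the sets of $y\in M$ with $|y-z|<2^{-q}$ and $|y-z|\le2^{1-q}$ respectively. There are at most $C2^{qd}$ cells of level $q$. Their cores cover $M$, and their supports have diameter at most $C_02^{-q}$.

Let $t^{\mathfrak c}$ be obtained from $t$ by replacing the coordinates $(b,B)$ of $\mathfrak c$ by zero. Then $f_t=f_{t^{\mathfrak c}}$ off the support of $\mathfrak c$. Put $a_q=\varepsilon e^{-q^2}$.

\begin{Lem}\label{cell}
Fix a cell $\mathfrak c$ of level $q$, a point $y$ of its core, and all coordinates of $t$ other than those of $\mathfrak c$. With respect to the coordinates of $\mathfrak c$, the following hold.
\begin{enumerate}
\item For every Borel set $T\subset M$, the probability that $f_t(y)\in T$ is at most $Ca_q^{-p}\vol T$.
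\item Let $A_-$ be a linear isomorphism onto $T_yM$. Let $A_+(y')$ be an isomorphism defined on $T_{y'}M$, depending measurably on $y'$. With $y'=f_t(y)$ and $1\le l\le d$, the probability that
\[
\|{\wedge^l}(A_+(y')\,D_yf_t\,A_-)\|<\tau\,\|{\wedge^l}A_+(y')\|\,\|{\wedge^l}A_-\|
\]
is at most $Ca_q^{-d^2}\tau$.
\item At each parameter there is a direction along which $f_t(y)$ is constant and the derivative of $D_yf_t$ equals $D_yf_t$.
\end{enumerate}
\end{Lem}

\begin{proof}
Put $b'=b+B(y-z)$. The pair $(b',B)$ has a bounded density on a bounded set. Near $y$ we have
\[
f_t=\Pi\big(w+a_q(b'+B(\cdot-y))\big),
\]
where $w$ does not depend on $(b',B)$. Since $\Pi$ is a submersion, (1) follows by integrating over $b'$.

For fixed $b'$, the point $y'$ is fixed. The map $B\mapsto D_yf_t$ is then affine and onto $\operatorname{Hom}(T_yM,T_{y'}M)$, and its singular values are at least $ca_q$. This gives (3).

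For (2), use orthonormal bases of singular vectors of $A_-$ and $A_+(y')$. The norm on the left is at least $\|{\wedge^l}A_+\|\,\|{\wedge^l}A_-\|$ times the absolute value of the leading $l\times l$ minor of $D_yf_t$. In a bounded set of matrices, the condition that this minor is smaller than $\tau$ defines a set of volume at most $C\tau$.
\end{proof}

For a periodic orbit $O\subset\Lambda$, let $S_l(O)$ be the sum of its $l$ largest exponents. We say that $O$ has a \emph{gap at $l$} if $l=d$, or if its $l$-th and $(l+1)$-th exponents differ.

\begin{Lem}\label{periodic}
For almost every $t$, the following hold for all distinct periodic orbits $O,O'\subset\Lambda$.
\begin{enumerate}
\item If $O$ has a gap at $l\geq1$, then $S_l(O)\ne0$.
\item If both orbits have gaps at $l$ and $l'$, where $1\le l<l'$, then
\[
S_l(O)S_{l'}(O')-S_{l'}(O)S_l(O')\neq0.
\]
\end{enumerate}
\end{Lem}

\begin{proof}
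The orbits and their gaps persist under small changes of $t$. The parameter space is second countable, so it suffices to treat one local continuation. Choose a cell whose core contains one point of $O$ and whose support contains no other point of $O\cup O'$. Because of the gaps, the two expressions are $C^1$ functions of the coordinates of this cell.

Along the direction of Lemma \ref{cell}(3), both orbits stay fixed. The exponents of $O'$ are constant, and $S_l(O)$ has derivative $l/\#O$. The second expression therefore has derivative
\[
\big(lS_{l'}(O')-l'S_l(O')\big)/\#O.
\]
This is nonzero, since the gap at $l$ gives $S_l(O')/l>S_{l'}(O')/l'$. Both zero sets are null by the implicit function theorem and Fubini's theorem.
\end{proof}

\section{Proof of the main results}

\subsection{Proof of Theorem \ref{A}}
We first bound the cancellations in the derivative cocycle and estimate the volume of the sets $T_j$. We then prove the two inequalities separately.

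\subsubsection{Cancellations along typical orbits}
Call $x$ \emph{$(N,\delta)$-separated} if the points $x,fx,\dots,f^Nx$ are pairwise more than $\delta$ apart.

\begin{Lem}\label{separated}
The points which are not $(N,\delta)$-separated have $m$-measure at most $CN^2\delta$.
\end{Lem}

\begin{proof}
It suffices to show that
\[
m\{x:d(f^ix,f^{i+h}x)\le\delta\}\le C\delta\qquad(i\ge0,\ h\ge1).
\]
We may assume $h\ge h_0$ for a large constant $h_0$. Indeed, for $h<h_0$ the event implies the same event with $hh_0$ and $C\delta$ in place of $h$ and $\delta$.

Disintegrate $m$ along smooth discs tangent to the unstable cones. Let $W$ be a ball of small fixed radius in the $f^{i+h}$-image of a slightly enlarged disc. By (H1), $f^{-h}$ contracts distances between points of $W$ by at least $1/2$. Hence $\{w\in W:d(w,f^{-h}w)\le\delta\}$ has diameter at most $4\delta$. By bounded distortion, it carries a fraction at most $C\delta^u$ of the image measure of $W$. Now sum over a cover by such balls with bounded overlap.
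\end{proof}

For integers $i\le i'$, write $A(i,i')=D_{f^ix}f^{i'-i}$. The \emph{cancellation} along the last $n$ steps before $x$ is
\[
\ell_n(x)=\max_{1\le l\le d}\ \max_{-n\le i\le i'\le i''\le0}\ \log\frac{\|{\wedge^l}A(i',i'')\|\,\|{\wedge^l}A(i,i')\|}{\|{\wedge^l}A(i,i'')\|}.
\]
It satisfies $0\le\ell_n\le Cn$.

\begin{Prop}\label{cancel}
For almost every $t$, for all large $n$ and all $a\in[(\log n)^5,n]$,
\[
\mu\{\ell_n>a\}\le\exp(-a^{1/3}).
\]
\end{Prop}

\begin{proof}
Let $N=n^2$. For an integer $a\in[(\log n)^5-2,n]$, put $q=\lceil a^{2/5}\rceil$. Consider the event that $x'\sim m$ is $(N,C_02^{-q})$-separated and that $\ell_n(f_t^Nx')>a$.

Fix the indices $l,i,i',i''$ responsible for the cancellation; necessarily $i<i'<i''$. Fix also a cell $\mathfrak c$ of level $q$ whose core contains $y=f_t^{N+i'}x'$. No other point of the segment lies in the support of $\mathfrak c$. Consequently $y$ and $A_-=A(i,i')$ are the same as for $f_{t^{\mathfrak c}}$. Moreover,
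\[
A(i'+1,i'')=D_{y'}f_{t^{\mathfrak c}}^{\,i''-i'-1},\qquad y'=f_t(y).
\]
Lemma \ref{cell}(2) applies with $\tau=Ce^{-a}$. Summing over indices and cells, the event has $\PP\times m$-probability at most
\[
Cn^3\,2^{qd}a_q^{-d^2}e^{-a}\le e^{-a/2}
\]
for large $n$, because $q^2=O(a^{4/5})$ and $\log n=O(a^{1/5})$.

By Markov's inequality and the Borel--Cantelli lemma, for almost every $t$ the event has $m$-measure at most $e^{-a/4}$, for all large $n$ and all these $a$. By Lemma \ref{separated}, the non-separated points have measure at most $Cn^42^{-q}\le\exp(-ca^{2/5})$.

Finally, use the coupling in (H3). If $d(x,f^Nx')\le\theta^N$, then the two values of $\ell_n$ differ by at most $e^{Cn}\theta^{n^2}<1$. Applying the above with $\lfloor a\rfloor-1$ proves the proposition for real $a$.
\end{proof}

\subsubsection{The volume of local preimages}

\begin{Lem}\label{volume}
There is $c_0>0$ with the following property. Suppose that $x\in\Lambda$, $\ell_j(x)\le a$, $(j+1)\rho e^{2a}\le c_0$ and $0<r\le1$. Then
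\[
c\rho^dV_j(x,r)\le\vol T_j(f^{-j}x;\rho,r)\le CV_j(x,r).
\]
\end{Lem}

\begin{proof}
Work in exponential charts along the orbit of $f^{-j}x$. Let $F$ represent $f^j$, let $T$ represent the set in question, and put $A=A(-j,0)=A_j\cdots A_1$. For $v,v'\in T$, the mean value formula at each step gives
\[
F(v)-F(v')=\tilde A(v-v'),\qquad \tilde A=\tilde A_j\cdots\tilde A_1,\qquad\|\tilde A_i-A_i\|\le C\rho.
\]
The derivative $DF(v)$ is a product of the same kind.

Expand $\wedge^l\tilde A$ in the errors $\wedge^l\tilde A_i-\wedge^lA_i$. A term with $h$ errors cuts the original product at no more than $2h$ places. By the definition of $\ell_j$, its norm is at most $(C\rho e^{2a})^h\|{\wedge^l}A\|$. Thus, for small $c_0$,
\begin{equation}\label{stable}
\|{\wedge^l}\tilde A-{\wedge^l}A\|\le\big((1+C\rho e^{2a})^j-1\big)\|{\wedge^l}A\|\le\tfrac12\|{\wedge^l}A\|
\end{equation}
for every $l$.

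Choose orthonormal coordinates in which $A=\operatorname{diag}(\alpha_1,\dots,\alpha_d)$. Let $h$ be the number of $\alpha_i$ greater than $r$, and write $V_j=V_j(x,r)$. Then
\[
V_j^{-1}=r^{-h}\|{\wedge^h}A\|=\max_{0\le l\le d}r^{-l}\|{\wedge^l}A\|.
\]
Define
\[
\Theta(v)=\big(F_1(v)/r,\dots,F_h(v)/r,\ v_{h+1},\dots,v_d\big).
\]
Consider the $2d\times d$ matrix whose rows are those of the identity and of $\tilde A/r$. By \eqref{stable}, all its $d\times d$ minors are at most $\frac32V_j^{-1}$ in absolute value. The minor formed by the rows which occur in $\Theta$ is at least $\frac12V_j^{-1}$ in absolute value. By Cramer's rule, every row is a combination of these rows with coefficients of size at most $3$. Therefore, on $T$,
\begin{gather}
|v-v'|+r^{-1}|F(v)-F(v')|\le C|\Theta(v)-\Theta(v')|,\label{cramer}\\
\tfrac12V_j^{-1}\le|\det D\Theta|\le\tfrac32V_j^{-1}.\notag
\end{gather}
So $\Theta$ is injective on $T$. Its image lies in the ball of radius $2$, which gives the upper bound.

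Now suppose that $v\in T$ and $|\Theta(v)|\le c\rho$. For small $c$, \eqref{cramer} with $v'=0$ and (H2) show that all inequalities defining $T$ are strict at $v$. Hence $\Theta(T)$ is both open and closed in the ball of radius $c\rho$, and so contains this ball. The lower bound follows from the estimate on the Jacobian.
\end{proof}

In the rest of this subsection we put
\[
r=e^{-n},\qquad \rho=\exp(-(\log n)^6),\qquad N=n^2,\qquad J=\lceil C_1n\rceil.
\]
Since $V_j\le Ce^{-cj}$, we can choose $C_1$ so that for $j>J$ both $V_j(x,r)$ and the volume in (H2) are at most $r^d=V_0(x,r)$.

Let $X_n=\{x\in\Lambda:\ell_J(x)\le(\log J)^5\}$. By Proposition \ref{cancel}, $\mu(X_n^c)\le n^{-2}$ for large $n$. For $x\in X_n$ and $j\le J$, Lemma \ref{volume} applies with $\rho/2$, $\rho$ and $2\rho$.

\subsubsection{Lower bound for the measure of balls}
Let $\eta=\exp(-(\log n)^7)$, fix $j\le J$, and put
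\[
Y=\{x\in X_n:\mu(B(x,r))<\eta V_j(x,r)\}.
\]
Choose a maximal subset $\{x_i\}\subset Y$ such that $f^{-j}x_{i'}\notin T_j(f^{-j}x_i;\rho,r)$ whenever $i\ne i'$. The sets $T_j(f^{-j}x_i;\rho/2,r/2)$ are disjoint. Lemma \ref{volume} therefore gives
\[
\sum_iV_j(x_i,r)\le C\rho^{-d}.
\]
By maximality the balls $B(x_i,r)$ cover $Y$, so $\mu(Y)\le C\eta\rho^{-d}$.

This bound is summable over $j\le J$ and over $n$. Hence, for $\mu$-almost every $x$ and all large $n$,
\begin{equation}\label{lower}
\mu(B(x,e^{-n}))\ge\exp(-(\log n)^7)\,V(x,e^{-n}).
\end{equation}

\subsubsection{Upper bound for the measure of balls}
Let $K\ge1$ be a Lipschitz constant for all the maps $f_t^{-1}$. Let $G$ be the set of $(N,(K+3)\rho)$-separated points. For $x,y\in\operatorname{supp}m$, write $x_i=f_t^ix$ and $y_i=f_t^iy$. Put
\[T_j=T_j(x_{N-j};\rho,r),\qquad 0\le j\le N.
\]
Let $Y_j(x)$ be the set of $y\in G$ for which $j$ is the largest index in $[0,N]$ with $y_{N-j}\in T_j$. As $r\le\rho$, these sets partition $\{y\in G:d(y_N,x_N)\le r\}$. Define
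\[
Z(x)=\sum_{j=0}^N\frac{m(Y_j(x))}{\vol T_j}.
\]
Then
\begin{equation}\label{Z}
m\{y\in G:d(y_N,x_N)\le r\}\le Z(x)\max_{j\le N}\vol T_j.
\end{equation}

\begin{Lem}\label{pairs}
We have $\displaystyle\int\!\!\int_GZ\,dm\,d\PP\le\exp(C(\log n)^{12})$.
\end{Lem}

\begin{proof}
The term $j=N$ is bounded because $m$ has bounded density. Let $j<N$, $x\in G$ and $y\in Y_j(x)$, and put $i=N-j-1$. Then
\[
\rho<d(x_i,y_i)\le K\rho.
\]
Let $q$ be the least integer with $C_02^{-q}\le\rho$. Take a cell $\mathfrak c$ of level $q$ whose core contains $y_i$.

The support of $\mathfrak c$ does not contain $x_i$. Since $y\in G$, it contains none of $y_0,\dots,y_{i-1}$. Since $x\in G$, it is at distance more than $\rho$ from every $x_{i'}$ with $i'\ne i$. It follows that the segment $x_0,\dots,x_N$, the point $y_i$ and the whole set $T_j$ are the same for $f_t$ and for $f_{t^{\mathfrak c}}$.

Denote by $y_i^{\mathfrak c}$ and $T_j^{\mathfrak c}$ the objects defined using $f_{t^{\mathfrak c}}$. We have shown that
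\[
\frac{\mathbf 1[x\in G,\ y\in Y_j(x)]}{\vol T_j}\le\sum_{\mathfrak c\text{ of level }q}\mathbf 1[y_i^{\mathfrak c}\in\text{core of }\mathfrak c]\ \frac{\mathbf 1[f_t(y_i^{\mathfrak c})\in T_j^{\mathfrak c}]}{\vol T_j^{\mathfrak c}}.
\]
Neither $y_i^{\mathfrak c}$ nor $T_j^{\mathfrak c}$ depends on the coordinates of $\mathfrak c$. By Lemma \ref{cell}(1), each summand has $\PP$-integral at most $Ca_q^{-p}$. Integrating over $x,y$ and summing over $j$ gives the bound $CN2^{qd}a_q^{-p}$. Since $q=O((\log n)^6)$, the lemma follows.
\end{proof}

Put $Q_n=\exp(\frac12(\log n)^{13})$. By Lemma \ref{pairs}, Markov's inequality and the Borel--Cantelli lemma, almost every $t$ satisfies
\[
m\{x\in G:Z(x)>Q_n\}\le n^{-2}
\]
for all large $n$. Fix such a $t$. By Lemma \ref{separated}, also $m(G^c)\le n^{-2}$.

Take the coupling $(x,x')$ of (H3). Let $\mu'\le\mu$ be the first marginal of its restriction to the event
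\[
x'\in G,\qquad d(x,f^Nx')\le\theta^N.
\]
The measure $\mu''=\mu-\mu'$ has mass at most $Cn^{-2}$. With probability at least $1-Cn^{-2}$, this event holds together with $Z(x')\le Q_n$ and $x\in X_n$. Assume that this is the case.

For $j\le J$ the last $j$ points of the two orbits are $e^{CJ}\theta^N$-close. Hence
\[
T_j(f^{N-j}x';\rho,r)\subset T_j(f^{-j}x;2\rho,2r).
\]
By Lemma \ref{volume}, the set on the left has volume at most $CV(x,r)$. For $j>J$ the same holds by the choice of $J$. As $\theta^N\le r/4$, inequality \eqref{Z} yields
\begin{equation}\label{restricted}
\mu'(B(x,r/2))\le CQ_nV(x,r).
\end{equation}

It remains to compare $\mu'$ with $\mu$. A ball of radius $r/2$ is a union of boundedly many sets of diameter at most $r/2$. Therefore
\[
\int\frac{\mu''(B(x,r/2))}{\mu(B(x,r/2))}\,d\mu(x)=\int\!\!\int_{B(y,r/2)}\frac{d\mu(x)}{\mu(B(x,r/2))}\,d\mu''(y)\le Cn^{-2}.
\]
So $\mu(B(x,r/2))\le2\mu'(B(x,r/2))$ outside a set of measure $Cn^{-2}$. With \eqref{restricted} and the Borel--Cantelli lemma, we get
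\begin{equation}\label{upper}
\mu(B(x,e^{-n}/2))\le CQ_nV(x,e^{-n})
\end{equation}
for $\mu$-almost every $x$ and all large $n$.

Multiplying $r$ by a bounded factor changes $V(x,r)$ by a bounded factor. Thus \eqref{lower} and \eqref{upper} extend to all small radii, and Theorem \ref{A} is proved. \qed

\subsection{Singular values and Birkhoff sums}
This subsection prepares the proof of Theorem \ref{B}. Fix $t$ as in Proposition \ref{cancel}. Put
\[
H_j^l(x)=\log\|{\wedge^l}A(-j,0)\|,\qquad G_j^l=2H_j^l-H_j^{l-1}-H_j^{l+1}.
\]
For $1\le l<d$ we have $G_j^l=\log(\alpha_l/\alpha_{l+1})\ge0$, and $G_j^l/j\to\lambda_l-\lambda_{l+1}$ almost everywhere. Subadditivity of $H^{l\pm1}$ and the definition of $\ell$ give
\begin{equation}\label{super}
G^l_{i+j}\ge G^l_j+G^l_i\circ f^{-j}-2\ell_{i+j}.
\end{equation}

\begin{Lem}\label{equal}
If $\lambda_l=\lambda_{l+1}$, then $G^l_j=O(j^{1/3})$ almost everywhere.
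\end{Lem}

\begin{proof}
Proposition \ref{cancel} gives $\int\ell_n\,d\mu\le C(\log n)^5$ for $n\ge2$. Integrate \eqref{super} with $i=j$, iterate, and use $n^{-1}\int G^l_n\,d\mu\to0$. This gives
\[
\int G_n^l\,d\mu\le2\sum_{i\ge1}2^{-i}\int\ell_{2^in}\,d\mu\le C(\log n)^5.
\]
Hence, almost everywhere, $G_n^l\le n^{1/3}$ for all large powers $n$ of $2$. For $j\le n$, \eqref{super} gives $G^l_j\le G^l_n+2\ell_n$, and eventually $\ell_n\le(\log n)^5$.
\end{proof}

We define $E^l$ and $\psi_l$ as in the introduction whenever $l=d$ or $\lambda_l>\lambda_{l+1}$.

\begin{Lem}\label{gap}
If $l=d$ or $\lambda_l>\lambda_{l+1}$, then $\psi_l$ is well approximable, and almost everywhere
\[
H_j^l=\sum_{i=1}^j\psi_l\circ f^{-i}+O((\log j)^5).
\]
\end{Lem}

\begin{proof}
The case $l=d$ is immediate. Let $\gamma=\lambda_l-\lambda_{l+1}>0$. We first show that
\begin{equation}\label{ld}
\mu\{G_n^l<cn\}\le C\exp(-n^{1/9}).
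\end{equation}
Cut the last $n$ steps into blocks of length $b=\lfloor\sqrt n\rfloor$, with a remainder. The function $G_b^l$ is $e^{Cb}$-Lipschitz, so its value on a block is determined to within $1$ by the symbols at distance at most $Cb$ from that block. Select $h\ge c\sqrt n$ blocks for which these windows of symbols are disjoint.

For a selected block, consider the event that $G_b^l<\gamma b/2$ at some point with the same symbols in the window. This event implies $G_b^l<\gamma b/2+1$, so its probability $\delta_b$ tends to $0$. By (H4), at least half of these events occur with probability at most $2^h(C\delta_b)^{h/2}\le2^{-h}$.

Suppose that fewer than half occur and that $\ell_n\le n^{1/3}$. Repeated use of \eqref{super}, with $G^l\ge0$ on the remaining blocks, gives
\[
G_n^l\ge\gamma bh/4-Cn^{5/6}\ge cn.
\]
Together with Proposition \ref{cancel}, this proves \eqref{ld}.

Let $E_n(x)\subset T_xM$ be spanned by the first $l$ left singular vectors of $A(-n,0)$. The matrices $A(-n-1,0)$ and $A(-n,0)$ differ by a factor on the right which is bounded and has bounded inverse. Hence $\operatorname{dist}(E_n,E_{n+1})\le Ce^{-G_n^l}$. Also $E_n\to E^l$ almost everywhere. So, outside a set of measure at most $C\exp(-n^{1/10})$,
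\begin{equation}\label{conv}
G^l_n\ge cn\quad\text{and}\quad\operatorname{dist}(E_n,E^l)\le Ce^{-cn}.
\end{equation}
Take two points satisfying \eqref{conv} whose symbols agree on $[-C'n,C'n]$, with $C'$ large. Their matrices $A(-n,0)$, and hence their spaces $E_n$, are exponentially close. So are their values of $\psi_l$. Since $\psi_l$ is bounded, it is well approximable.

Finally, for almost every $x$ and large $j$, \eqref{conv} holds at $f^{-j}x$ with $n=j^2$. Up to a relative error $Ce^{-cn}$, the map $\wedge^lA(-j-n,-j)$ then has rank one and image $\wedge^lE^l(f^{-j}x)$. Since $e^{Cj-cn}\to0$, it follows that
\[
H^l_{j+n}(x)-H_n^l(f^{-j}x)=\sum_{i=1}^j\psi_l(f^{-i}x)+o(1).
\]
The left side lies between $H_j^l(x)-\ell_{j+n}(x)$ and $H_j^l(x)$. Proposition \ref{cancel} finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{B}}
Fix $t$ for which Theorem \ref{A}, Lemma \ref{periodic} and Proposition \ref{cancel} hold.

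Pesin's formula for $f$ and Ruelle's inequality for $f^{-1}$ give $S_d\le0$. Suppose that $S_d=0$. Then $\mu$ is the equilibrium state, with pressure zero, of both $-\log|\det Df|_{E^u}|$ and $\log|\det Df|_{E^s}|$. These H\"older potentials are then cohomologous \cite{Bo}, so $S_d(O)=0$ for every periodic orbit. This contradicts Lemma \ref{periodic}(1). Hence $S_d<0$.

The function $l\mapsto S_l$ is affine on $[k_-,k_+]$, with slope $-\chi$, and its affine extension vanishes at $D$. In particular $\int\psi\,d\mu=0$. By Lemma \ref{gap}, Proposition \ref{gordin} applies to $\psi$ and to $\psi_{k_\pm}-S_{k_\pm}$. Write
\[
\Psi_j=\sum_{i=1}^j\psi\circ f^{-i},
\]
and let $\sigma^2=\chi\varsigma^2$ be its asymptotic variance.

\subsubsection{Positivity of the variance}

\begin{Lem}\label{positive}
We have $\sigma>0$.
\end{Lem}

\begin{proof}
Suppose not. Then $\psi=\Phi-\Phi\circ f^{-1}$ with $\Phi\in L^1(\mu)$. We construct two periodic orbits which have gaps at $k_\pm$ and satisfy
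\begin{equation}\label{livsic}
(1-s)S_{k_-}(O)+sS_{k_+}(O)=0.
\end{equation}
This contradicts Lemma \ref{periodic}(2).

For $l=k_\pm$, the cocycle $\wedge^lDf$ has a simple top exponent. By the Oseledets--Pesin reduction \cite{BP}, there are measurable frames in which it takes the form
\[
\operatorname{diag}(\beta(x),B(x)),\qquad\|B(x)\|\le e^{-\gamma}|\beta(x)|.
\]
Here $\gamma>0$, and the scalar $\beta$ is bounded away from $0$ and $\infty$ in absolute value. At $f^ix$, the frames and their inverses have norm at most $K(x)e^{\kappa|i|}$. We take $\kappa$ much smaller than $\gamma$ and than the contraction rate of the coding.

By Lusin's theorem, there is a compact set of sequences of positive measure on which $K$ is bounded and the frames are continuous, for both values of $l$. Intersect it with a small cylinder, defined by the coordinates in $[-n_0,n_0]$, to obtain a set $X$ of positive measure.

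Choose $x\in X$ and $n>n_0$ with $f^nx\in X$. Let $w=\omega_0(x)\cdots\omega_{n-1}(x)$, and let $O$ be the periodic orbit coded by $w$. For $x'\in X$ and $h\ge1$, let $y=y_h(x')$ be obtained by inserting $h$ copies of $w$ between the coordinates $-1$ and $0$ of $x'$, with the first copy starting at time $0$.

The orbit of $y$ shadows the past of $x'$, then $h$ copies of the segment $x,\dots,f^nx$, and then the future of $x'$. At $i$ steps from the nearest junction, the shadowing error is at most $Ce^{-c(n_0+i)}$. Along $y$, use the frames of the shadowed points, identifying nearby tangent spaces by parallel transport. In these frames the cocycle differs from the block diagonal one by at most $\eta e^{-ci}$. Here $\eta\to0$ as $n_0\to\infty$; at the junctions this uses the continuity of the frames.

For small $\eta$, the cone $\{(v_1,v'):|v'|\le|v_1|\}$ is therefore strictly invariant and uniformly contracted projectively. The same is true along $O$. Thus $O$ has a gap at $l$, and its top eigenline is the invariant line in the cone. For almost every $x'$, the invariant line in the cone along $y$ is $\wedge^lE^l$.

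We compare these lines using the contraction of the cone. Outside the inserted word, the line along $y$ is close to the line along $x'$. Inside it, the line along $y$ is close to the line along $O$. In both cases the difference decays exponentially with the distance to the two ends of the inserted word, and so does the distance between the base points. The constants may depend on $w$, but not on $h$ or $x'$. The factors $e^{\kappa|i|}$ do not affect summability. Summing these differences, we obtain, uniformly in $h$, $x'$ and $b\ge1$,
\begin{multline}\label{insert}
\sum_{i=-b}^{nh+b-1}\psi(f^iy)-\sum_{i=-b}^{b-1}\psi(f^ix')\\
=nh\big((1-s)S_{k_-}(O)+sS_{k_+}(O)\big)+O(1).
\end{multline}

Now fix $h$. By (H4), the image of $\mu|_X$ under $y_h$ is at most a constant multiple of $\mu$. So for almost every $x'$ the left side of \eqref{insert} equals
\[
\big(\Phi(f^{nh+b-1}y)-\Phi(f^{b-1}x')\big)-\big(\Phi(f^{-b-1}y)-\Phi(f^{-b-1}x')\big).
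\]
In each bracket the two sequences agree on $[-b+1,b-1]$. Approximating $\Phi$ in $L^1$ by functions of finitely many symbols, we see that both brackets tend to zero in $L^1(\mu|_X)$ as $b\to\infty$. The main term on the right of \eqref{insert} is therefore bounded independently of $h$. This gives \eqref{livsic}.

The orbit $O$ meets the chosen cylinder. Since $\mu$ has no atoms, we may repeat the construction with a cylinder disjoint from $O$. This produces the second orbit.
\end{proof}

\subsubsection{Proof of the theorem}
It suffices to consider $r=e^{-n}$ with $n$ an integer. Fix a typical $x$, and put
\[
v_j=\log V_j(x,e^{-n})=\min_{0\le l\le d}\big(-ln-H_j^l\big).
\]
By Theorem \ref{A},
\begin{equation}\label{reduction}
R(x,e^{-n})=Dn+\max_{j\le J}v_j+O((\log n)^{13}).
\end{equation}
By the Oseledets theorem, uniformly for $j\le J$,
\[
v_j=n\,W(j/n)+o(n),\qquad W(\tau)=\min_l(-l-\tau S_l).
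\]
Averaging the terms $l=k_-$ and $l=k_+$ with weights $1-s$ and $s$ shows that $W\le-D$. Equality holds at $\tau=1/\chi$.

\medskip
\emph{The case $s>0$.} Here $S_{k_-}>0>S_{k_+}$, so $1/\chi$ is the only maximum point of $W$. The maximum in \eqref{reduction} is thus attained at some $j=j_0+o(n)$, where $j_0=\lfloor n/\chi\rfloor$. For such $j$, the minimum defining $v_j$ is attained in $k_-\le l\le k_+$. By Lemma \ref{equal}, $H_j^l$ is affine in $l$ on this range, up to $O(n^{1/3})$. Lemma \ref{gap} then gives
\[
v_j=\min(v_j^-,v_j^+)+O(n^{1/3}),\qquad v_j^\pm=-k_\pm n-\sum_{i=1}^j\psi_{k_\pm}(f^{-i}x).
\]
By Proposition \ref{gordin}(2),
\[
v_j^\pm=-Dn-(j-j_0)S_{k_\pm}+O(n^{0.51}).
\]
Hence the maximizing $j$ satisfies $|j-j_0|\le n^{0.52}$, and $v_j^--v_j^+$ changes sign in this range. Using Proposition \ref{gordin}(2) again, throughout this range we have
\begin{align*}
\min(v_j^-,v_j^+)&\le(1-s)v_j^-+sv_j^+\\
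&=-Dn-\Psi_j=-Dn-\Psi_{j_0}+O(n^{0.27}).
\end{align*}
At the change of sign the inequality is an equality up to $O(1)$, because $\psi_{k_\pm}$ are bounded. We conclude that, almost everywhere,
\[
R(x,e^{-n})=-\Psi_{\lfloor n/\chi\rfloor}(x)+O(n^{1/3}).
\]
Proposition \ref{gordin}(1) now gives item (1) in this case. It also gives item (3), since $s>0$ whenever $D$ is not an integer.

\medskip
\emph{The case $s=0$.} Now $D=k_-$ and $S_{k_-}=0$, so $-\chi<\lambda_{k_-}<0$. For $\tau>1/\chi$ we have $W(\tau)<-D$. The maximizing $j$ is therefore at most $(1+o(1))n/\chi$. By Lemma \ref{gap}, for all $j\le J$,
\[
v_j\le-Dn-H_j^{k_-}=-Dn-\Psi_j+O((\log n)^5).
\]
The law of the iterated logarithm for $\Psi_j$ gives $\limsup R/L\le\sigma/\sqrt\chi$.

Conversely, fix $\tau$ with $1/|\lambda_{k_-}|<\tau<1/\chi$. For $j=\lfloor\tau n\rfloor$ and large $n$, the minimum defining $v_j$ is attained at $l=k_-$. The preceding inequality is then an equality, so $\limsup R/L\ge\sigma\sqrt\tau$. Letting $\tau\to1/\chi$ proves item (1) in this case too.

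\medskip
By item (1), the upper limit of $\mu(B(x,r))/(r^De^{cL(r)})$ is almost everywhere zero if $c>\varsigma$, and almost everywhere infinite if $c<\varsigma$. Proposition \ref{density} gives item (2). The value $c=0$ is covered because $\varsigma>0$ by Lemma \ref{positive}. Theorem \ref{B} is proved. \qed

\end{document}
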